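\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sph}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\SU}{\operatorname{SU}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[The second BNSR sets of projective groups]{The second Bieri--Neumann--Strebel--Renz sets of projective groups}
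\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delzant proved that the BNS set $\Sigma^1$ of a K\"ahler group is the complement of finitely many rational subspheres. We prove that nothing of this kind holds in degree two. A pair of sets $\Omega\subseteq\Omega'\subseteq\Sph^{k-1}$ is a rational linear slice of the pair $\Sigma^2(G)\subseteq\Sigma^2(G;\Z)$, for the fundamental group $G$ of some smooth complex projective surface, if and only if both sets are effectively open. The same condition characterises the slices for arbitrary finitely presented groups.

In particular, the second BNSR sets of a K\"ahler group can be asymmetric, irrational and non-polyhedral. We also obtain a projective group with an epimorphism onto $\Z$ whose kernel is of type $\mathrm{FP}_2$ but not finitely presented, and a projective group for which it is undecidable which integral characters have finitely presented kernel.
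\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Delzant's Theorem and the higher invariants}

The character sphere $\Sph H^1(G,\R)=(H^1(G,\R)\setminus\{0\})/\R_{>0}$ of a finitely presented group $G$ contains three open subsets
\[
\Sigma^2(G)\subseteq\Sigma^2(G;\Z)\subseteq\Sigma^1(G),
\]
the Bieri--Neumann--Strebel--Renz (BNSR) sets of degree at most two. An epimorphism $\phi\colon G\to\Z^k$ embeds $\Sph^{k-1}:=\Sph H^1(\Z^k,\R)$ into the character sphere. We call the preimage of a subset under this embedding its \emph{$\phi$-slice}. The slices control the finiteness properties of $\ker\phi$.

\begin{thrm}[\cite{BNS}, \cite{BR}, \cite{Ren}]\label{kernels}
The kernel of $\phi$ is finitely generated (respectively, of type $\mathrm{FP}_2$; finitely presented) if and only if the $\phi$-slice of $\Sigma^1(G)$ (respectively, of $\Sigma^2(G;\Z)$; of $\Sigma^2(G)$) is the whole of $\Sph^{k-1}$.
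\end{thrm}

For K\"ahler groups the first of these properties is completely understood.

\begin{thrm}[Delzant, \cite{Del}]\label{delzant}
Let $X$ be a compact K\"ahler manifold. The complement of $\Sigma^1(\pi_1(X))$ consists of the classes pulled back along the finitely many fibrations of $X$ over hyperbolic orbicurves.
\end{thrm}

Rogov \cite{Rog} extended this statement to smooth quasi-projective varieties. Yuan Liu \cite{Liu}, who points out a gap in the Lefschetz theorem used in \cite{Rog}, has given a different proof. For all these groups, therefore, $\Sigma^1$ is symmetric under $\chi\mapsto-\chi$, and its complement is a finite union of rational subspheres. This is a strong restriction. It is the source of Delzant's theorem that solvable K\"ahler groups are virtually nilpotent, and of the tropical descriptions of $\Sigma^1$ in \cite{Suc}, \cite{Rog} and \cite{LL}.

It is natural to ask what remains true when finite generation is replaced by finite presentability. Tropical upper bounds exist in every degree (\cite{Suc}, \cite{LL}, \cite{LS}). Llosa Isenrich and Py \cite{LP} showed that on an aspherical compact K\"ahler $m$-fold the real part of a holomorphic $1$-form with finitely many zeros lies in $\Sigma^{m-1}\cap-\Sigma^{m-1}$, and they asked for a description of the higher sets for aspherical K\"ahler manifolds. Complex Morse theory has produced many kernels with exotic finiteness properties (\cite{DPS}, \cite{LP}), but it treats $\chi$ and $-\chi$ alike, and in these examples the failure of finiteness is visible in homology. We know of no earlier example of a K\"ahler group whose set $\Sigma^2$ is asymmetric, is non-polyhedral, or differs from its homological version.

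\subsection{Main results}

We determine all possible slices of the second BNSR sets of K\"ahler groups. For a finite set $S\subset\Z^k$ put
\[
\operatorname{cone}(S):=\{[\chi]\in\Sph^{k-1}\mid\chi(s)>0\text{ for all }s\in S\}.
\]
Every open subset of $\Sph^{k-1}$ is a union of such cones. It is called \emph{effectively open} if it is the union of a recursively enumerable, possibly empty, family of them.

\begin{mainthm}[Section \ref{proof of A}]\label{main}
Let $k\ge1$ and $\Omega\subseteq\Omega'\subseteq\Sph^{k-1}$. The following are equivalent:
\begin{itemize}
\item[(i)] $\Omega$ and $\Omega'$ are effectively open;
\item[(ii)] there are a finitely presented group $G$ and an epimorphism $\phi\colon G\to\Z^k$ such that the $\phi$-slices of $\Sigma^2(G)$ and $\Sigma^2(G;\Z)$ are $\Omega$ and $\Omega'$;
\item[(iii)] there is such a pair $(G,\phi)$ in which $G$ is the fundamental group of a smooth complex projective surface and $\ker\phi$ is finitely generated.
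\end{itemize}
\end{mainthm}

In particular, the pair $(\Sigma^2(Q),\Sigma^2(Q;\Z))$ of \emph{any} finitely presented group $Q$ is a slice of the corresponding pair of a projective group.

We give three applications. The first shows that the phenomenon discovered by Bestvina and Brady \cite{BB} occurs among characters of K\"ahler groups.

\begin{mainthm}[Section \ref{applications}]\label{main bb}
There is a smooth projective surface $X$ and an epimorphism $\pi_1(X)\to\Z$ whose kernel is of type $\mathrm{FP}_2$ but is not finitely presented.
\end{mainthm}

The second shows that each structural consequence of Theorem \ref{delzant} mentioned above fails in degree two.

\begin{mainthm}[Section \ref{applications}]\label{main shapes}
For each of the following properties there is a projective group $G$ such that both $\Sigma^2(G)$ and $\Sigma^2(G;\Z)$ have it:
\begin{itemize}
\item[(i)] the set is not invariant under the antipodal map;
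\item[(ii)] its complement meets a rational great circle in a single, irrational, point;
\item[(iii)] its complement meets a rational great circle in a Cantor set.
\end{itemize}
In the last two cases the complement is not the spherisation of a finite union of tropical varieties.
\end{mainthm}

The third contrasts with the fact that, by Theorem \ref{delzant}, finite generation of the kernel of an integral character is decided by finitely many linear equations.

\begin{mainthm}[Section \ref{applications}]\label{main undecidable}
There is a smooth projective surface $X$ such that no algorithm decides, given $\chi\in H^1(X,\Z)$, whether $\ker\chi\subseteq\pi_1(X)$ is finitely presented.
\end{mainthm}

These results concern the invariants of the group $\pi_1(X)$, and not the invariants of the space $X$ defined in \cite{FGS}. We do not claim that our surfaces are aspherical. Thus we do not answer the question of \cite{LP}, but we show that no description in the style of Theorem \ref{delzant} is possible once asphericity is dropped.

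\subsection{Strategy of the proof}

The group $G$ is, up to finite index, a quotient of $\Pi=\pi_1(M'\setminus D)$, where $M'$ is a compact quotient of the complex $3$-ball and $D$ is a totally geodesic divisor. A Lefschetz theorem shows that the characters we use lie in $\Sigma^2(\Pi)$. Such a character $\chi$ lies in $\Sigma^2(G)$ exactly when each added relator is a product of conjugates of added relators by elements with $\chi>0$. A relator attached to a surface or a curve in $D$ always has this property, because it commutes with such an element. A relator attached to a point need not.

We use the relators attached to curves to write down a prescribed presentation, by means of chains of very small hyperplanes near the boundary sphere. Two relators attached to points then produce $\Omega$ and $\Omega'$. The main difficulty is that the arrangement has to be invariant under a cocompact lattice, and its translates might impose unwanted relations. We exclude this by extending a local system across all the translates.

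Several ingredients are borrowed. The Lefschetz theorem is a stratified version of that of Simpson \cite{Sim}, as used in \cite{LP}. The algebra uses a variant of Higman's rope trick \cite{Hig} and the wreath product embedding of \cite{NN}. Orbifold structures along geodesic divisors in congruence covers appear in \cite{ST}. Joining components by tubes to impose Wirtinger relations is classical in knot theory, and arrangements were used for a different universality theorem in \cite{KM}.

\subsection{Organisation of the paper}

Section \ref{prelim} contains preliminaries on BNSR sets and orbifolds. In Section \ref{algebra} we encode $(\Omega,\Omega')$ in a presentation of a special form. In Section \ref{periodic} we realise this presentation by an arrangement invariant under a surface group, and in Section \ref{compact} we pass to a cocompact lattice. Theorem \ref{main} is proved in Section \ref{proof of A} and the applications in Section \ref{applications}. Appendix \ref{lefschetz} contains the Lefschetz theorem.

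\section{Preliminaries}\label{prelim}

\subsection{The BNSR sets}

Let $X$ be the Cayley $2$-complex of a finite presentation of $G$, and let $\chi\colon G\to\R$ be a nonzero character. Denote by $X_t$ the full subcomplex on the vertices with $\chi\ge t$.

\begin{df}
One has $[\chi]\in\Sigma^1(G)$ if $X_t$ is connected for one, equivalently every, $t$. One has $[\chi]\in\Sigma^2(G)$ if in addition $\pi_1(X_0)\to\pi_1(X_t)$ is trivial for some $t\le0$. The set $\Sigma^2(G;\Z)$ is defined in the same way with $H_1$ in place of $\pi_1$.
\end{df}

We use the following standard facts (\cite{BR}, \cite{Ren}, \cite{FGS}). One may replace $X$ by any simply connected free cocompact $G$-complex with a $\chi$-equivariant height function, provided that connectedness too is required only after lowering $t$. Membership in each of the three sets is unchanged by restricting $\chi$ to a subgroup of finite index.

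\begin{lemma}\label{effective}
The slices of $\Sigma^2(G)$ and $\Sigma^2(G;\Z)$ are effectively open.
\end{lemma}
\begin{proof}
By the $\Sigma$-criteria (\cite{Ren}, \cite{BR}, \cite{FGS}), $[\chi]\in\Sigma^2(G)$ if and only if some equivariant cellular map $f\colon X\to X$ raises the height by a positive amount. Likewise, $[\chi]\in\Sigma^2(G;\Z)$ if and only if some equivariant chain endomorphism $f$ of $C_*(X)$ lifting $\operatorname{id}_\Z$ does so. After iterating $f$, we may require that for every cell $\sigma$ each vertex of the support of $f(\sigma)$ is strictly higher than each vertex of $\sigma$.

An equivariant map $f$ is described by finite combinatorial data, subject to finitely many equalities in $G$. These data can be recursively enumerated. For each of them, the characters of $\Z^k$ satisfying the height condition form a set $\operatorname{cone}(S)$ with $S$ computable from the data.
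\end{proof}

\subsection{A criterion for quotients}

Let $\chi$ be a nonzero character of a group $\Pi$, and let $N$ be the normal closure of given elements $\rho_1,\dots,\rho_m\in\ker\chi$. Put
\[
N_{\chi>t}:=\langle g\rho_jg^{-1}\mid\chi(g)>t,\ 1\le j\le m\rangle,\qquad N_\chi:=N_{\chi>0}.
\]
These subgroups are normal in $\ker\chi$, and $gN_{\chi>t}g^{-1}=N_{\chi>t+\chi(g)}$. The next lemma is in the spirit of the invariants of normal subgroups in \cite{BNS}.

\begin{lemma}\label{criterion}
Suppose that $\Pi$ is finitely presented and $[\chi]\in\Sigma^2(\Pi)$. Then $[\chi]\in\Sigma^1(\Pi/N)$, and
\begin{itemize}
\item[(i)] $[\chi]\in\Sigma^2(\Pi/N)$ if and only if every $\rho_j$ lies in $N_\chi$;
\item[(ii)] $[\chi]\in\Sigma^2(\Pi/N;\Z)$ if and only if every $\rho_j$ lies in $N_\chi[N,N]$.
\end{itemize}
\end{lemma}
\begin{proof}
If all $\rho_j$ lie in $N_\chi$, they lie in $N_{\chi>\epsilon}$ for some $\epsilon>0$. Then $N_{\chi>t}=N_{\chi>t+\epsilon}$ for all $t$, so all these groups equal $N$. Hence the condition in (i) is equivalent to $N=N_{\chi>t}$ for one, or every, $t$. The same holds modulo $[N,N]$.

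Let $X$ be the Cayley complex of $\Pi$ and put $Y_t=N\backslash X_t$. The Cayley complex $X'$ of $\Pi/N$ is obtained from $N\backslash X$ by attaching a cell along each $\rho_j$ at each vertex $g$. There is $c\ge0$ such that this cell lies in $X'_t$ if $\chi(g)\ge t+c$, and it does not if $\chi(g)<t$. Each $X'_t$ is connected.

For $t\le0$ the covering $X_t\to Y_t$ gives an epimorphism $\pi_1(Y_t)\to N$ with kernel $\pi_1(X_t)$. It induces a map $\pi_1(X'_t)\to N/N_{\chi>t-1}$ whose composition with $\pi_1(X'_0)\to\pi_1(X'_t)$ is onto. This proves necessity in (i).

Conversely, choose $t$ such that $\pi_1(X_0)\to\pi_1(X_t)$ is trivial. Then $\pi_1(Y_0)\to\pi_1(X'_t)$ factors through $N/N_{\chi>c}$. Since $\pi_1(Y_0)\to\pi_1(X'_0)$ is onto, this proves sufficiency. Abelianising all these maps gives (ii).
\end{proof}

\subsection{Orbifold groups}

The following is a form of the Godeaux--Serre construction.

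\begin{lemma}\label{orbifold}
Let $S$ be a smooth projective surface and $C\subset S$ a simple normal crossing divisor. The quotient of $\pi_1(S\setminus C)$ by the squares of all meridians is the fundamental group of a smooth projective surface.
\end{lemma}
\begin{proof}
This quotient is the fundamental group of the orbifold $\mathcal S$ with multiplicity two along $C$. The local groups act faithfully on the tangent bundle $\mathcal T$ of $\mathcal S$. Hence the orbifold $\mathbb P(\mathcal T^{\oplus3}\oplus\mathcal O^{\oplus3})$ has trivial local groups outside a closed subset $Z$ of codimension at least three. It has the same fundamental group as $\mathcal S$, and so does the complement of $Z$. It carries a positive orbifold line bundle, so its underlying space is projective \cite{Bai}. A general linear section of dimension two misses $Z$ and is smooth. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2]{GM}, it has the required fundamental group.
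\end{proof}

\section{Coloured presentations}\label{algebra}

\begin{df}
Let $\Lambda$ be a finitely presented group. In a finite free product
\[
\Lambda*(\Z/2)^3*(\Z/2)^3*\Z/2*\dots*\Z/2
\]
give the standard generators of each factor $(\Z/2)^3$ the colours $1,2,3$, and give the generators of the factors $\Z/2$ the colour $3$. A \emph{coloured presentation} over $\Lambda$ is a quotient $P$ of this group by finitely many relations $x=gyg^{-1}$, where $x,y$ are generators of the same colour and $g$ is arbitrary.
\end{df}

We write $K_P$ for the kernel of $P\to\Lambda$. Let $\epsilon_0$ and $\epsilon_1$ be the products of the standard generators of the two factors $(\Z/2)^3$, and let $\cN\subseteq K_P$ be their normal closure in $P$. The subgroups $\cN_\chi$ are defined using $\epsilon_0,\epsilon_1$. Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$.

\begin{prop}\label{presentation}
Let $\gamma_1,\dots,\gamma_k\in\Lambda$, and let $\Omega\subseteq\Omega'\subseteq\Sph^{k-1}$ be effectively open. There is a coloured presentation $P$ with the following property. Let $\phi\colon\Lambda\to\Q^k$ be any homomorphism with $\phi(\gamma_j)=e_j$, and use it to regard a nonzero character $\chi$ of $\Z^k$ as a character of $P$. Then
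\[
\epsilon_0,\epsilon_1\in\cN_\chi\iff[\chi]\in\Omega,\qquad
\epsilon_0,\epsilon_1\in\cN_\chi[\cN,\cN]\iff[\chi]\in\Omega'.
\]
\end{prop}

\begin{proof}
Let $\mathcal S$ and $\mathcal S'$ be recursively enumerable families of finite sets whose cones have unions $\Omega$ and $\Omega'$.

\medskip
\textbf{Step 1.} \textit{A recursively presented group $L$.} The elements $(u\cdot(12))^2$, with $u$ in the symmetric group $\mathfrak S_m$ and $u^2=1$, include the identity and generate the alternating group $\mathfrak A_m$. Fix $\nu$ such that, for $m=4$ and $m=6$, every element of $\mathfrak A_m$ is a product of $\nu$ of them.

The group $\Delta=\Z^{k+1}\rtimes\{\pm1\}$ is generated by finitely many involutions. Let $L_0$ be the free product of $\Delta$ with groups of order two generated by $r,f_1,\dots,f_\nu$. For $t\in\Z^{k+1}$ and $q\in\Z^k$ put
\[
y_t=\prod_{i=1}^\nu(tf_it^{-1}r)^2,\qquad b_q=y_{(q,0)},\qquad\delta_q=r\,b_qrb_q^{-1}.
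\]
Let $\Z^k=\Z^k\times0$ act on $L_0$ by fixing $\Delta$ and $r$ and by $q\cdot f_i=qf_iq^{-1}$. Then $q\cdot y_t=y_{t+q}$. Define $L$ by imposing on $L_0$ all $\Z^k$-translates of the relations
\begin{align}
b_0&=\prod_{s\in S}\delta_s^\bullet\,\delta_s^\bullet&&(S\in\mathcal S),\label{first}\\
b_0&=[\delta_0^\bullet,\delta_0^\bullet]\prod_{s\in S}\delta_s^\bullet\,\delta_s^\bullet&&(S\in\mathcal S').\label{second}
\end{align}
Here each $\bullet$ denotes conjugation by an element $y_{(0,i)}$ with $i\ge1$, and a new index $i$ is used at every occurrence in the whole list. The group $L$ is recursively presented, carries an action of $\Z^k$, and is generated by a finite set $Z_L$ of involutions containing $r$.

\medskip
\textbf{Step 2.} \textit{Representations of $L$.} Suppose $[\chi]\notin\Omega$. Put $m=4$ if $[\chi]\notin\Omega'$, and $m=6$ otherwise. Let $\overline L=\mathfrak S_m^\Delta\rtimes\Delta$ be the unrestricted wreath product, and identify $\mathfrak S_m$ with the coordinate subgroup at $1\in\Delta$. Map $\Delta$ to itself, $r$ to $(12)$, and each $f_i$ to an element of $\mathfrak S_m^\Delta$ of square one. Then $y_t$ maps into $\mathfrak S_m$, and its image depends only on the coordinates of the $f_i$ at $t^{-1}$. By the choice of $\nu$, the images of all the $y_t$ can be prescribed independently in $\mathfrak A_m$.

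Send $b_q$ to $(13)(24)$ if $\chi(q)\le0$, and to $1$ otherwise. Then
\begin{equation}\label{values}
\delta_q\mapsto(12)(34)\ \text{ if }\chi(q)\le0,\qquad\delta_q\mapsto1\ \text{ if }\chi(q)>0.
\end{equation}
We choose the conjugators separately for the $q$-translate of each relation. If $\chi(q)>0$, take them all trivial. Suppose $\chi(q)\le0$. If $[\chi]\notin\operatorname{cone}(S)$, some $s\in S$ has $\chi(q+s)\le0$. Make the corresponding factor equal to $(12)(34)\cdot(14)(23)=(13)(24)$, and all other factors trivial. The only remaining case is a relation \eqref{second} with $[\chi]\in\operatorname{cone}(S)$. Then $m=6$, and we use $[(12)(34),(13)(56)]=(13)(24)$. We obtain a homomorphism $L\to\overline L$, written $l\mapsto\overline l$, satisfying \eqref{values}.

\medskip
\textbf{Step 3.} \textit{The presentation.} By Higman's theorem \cite{Hig}, $L$ embeds in a finitely presented group $A$. Amalgamating $A$ with a dihedral group along each generator, we may assume that $A$ is generated by involutions. Let $A'$ be a second copy of $A$. For $z\in Z_L$ choose words $z_A$ and $z_{A'}$ representing $z$ in the two copies.

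Let $Z$ be the disjoint union of $Z_L$ and the generating sets of $A$ and $A'$. Let $\mathcal R$ be the finite set consisting of the relators of $A$ and $A'$, the commutators of $Z_L$ with the generators of $A$, and the words $z_Azz_{A'}^{-1}$. If a word $w$ in $Z_L$ is trivial in $L$, then $\mathcal R$ implies
\[
1=w(z_{A'})=w(z_A)\,w(z)=w(z).
\]

Now define $P$. The two factors $(\Z/2)^3$ have generators $(r_1,r_2,r)$ and $(r_1',r_2',x)$. The other coloured generators are the elements of $Z\setminus\{r\}$. The relations, all of the permitted form, are:
\begin{itemize}
\item[(a)] every word in $\mathcal R$ commutes with every element of $Z$;
\item[(b)] each $\gamma_j$ commutes with $r_1,r_2,r$ and the generators of $\Delta$, and $\gamma_jf_i\gamma_j^{-1}=e_jf_ie_j^{-1}$;
\item[(c)] $r_1'=r_1$, $r_2'=r_2$ and $x=b_0rb_0^{-1}$.
\end{itemize}
Here elements of $L$ are represented by fixed words in $Z_L$. By (a), a word in $Z_L$ that is trivial in $L$ commutes with $r$ in $P$.

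\medskip
\textbf{Step 4.} \textit{Sufficiency.} Let $F=\langle\gamma_1,\dots,\gamma_k\rangle$. The element $\epsilon_0=r_1r_2r$ commutes with $F$, so $\epsilon_0\in\cN_\chi$ for every $\chi\neq0$. Also $\epsilon_0\epsilon_1=rx=\delta_0$. If $\lambda\in F$ and $\phi(\lambda)=s$, then (b) expresses $\lambda b_0\lambda^{-1}$ as a word equal to $b_s$ in $L$. Hence $\lambda\delta_0\lambda^{-1}=\delta_s$ in $P$, and $\delta_s\in\cN_\chi$ whenever $\chi(s)>0$.

Suppose $[\chi]\in\operatorname{cone}(S)$, and let $g$ be the right-hand side of the corresponding relation. Then $g\in\cN_\chi$ in the case \eqref{first}, and $g\in\cN_\chi[\cN,\cN]$ in the case \eqref{second}. Since $g=b_0$ in $L$, we have $\delta_0=rgrg^{-1}$ in $P$. Both subgroups are normal in $K_P$, so $\delta_0$ and $\epsilon_1$ lie in the same subgroup as $g$.

\medskip
\textbf{Step 5.} \textit{Necessity.} Suppose $[\chi]\notin\Omega$, and take $L\to\overline L$ from Step 2. For each $q\in\Z^k$, amalgamate a copy $A'_q$ of $A$ with $A\times\overline L$ along the embedding
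\[
L\to A\times\overline L,\qquad l\mapsto(l,\overline{q\cdot l}).
\]
Let $J$ be the resulting tree product.

The group $K_P$ is generated by the elements $z_\lambda=\lambda z\lambda^{-1}$, for coloured generators $z$ and $\lambda\in\Lambda$. Its relations are the $\Lambda$-conjugates of those among the coloured generators, and each involves indices from a single coset $\lambda F$. Define $\theta\colon K_P\to J$ as follows. If $\lambda\notin F$, send all $z_\lambda$ to $1$. If $\lambda\in F$ and $q=\phi(\lambda)$, send the generators of $A$ and $A'$ with index $\lambda$ to those of $A$ and $A'_q$, and put
\[
z_\lambda\mapsto\overline{q\cdot z}\ \ (z\in Z_L),\qquad
(r_1)_\lambda,(r_1')_\lambda\mapsto\overline r,\qquad
(r_2)_\lambda,(r_2')_\lambda\mapsto1,\qquad
x_\lambda\mapsto\overline{b_qrb_q^{-1}}.
\]
The relations (a)--(c) hold by construction. So do those of the factors $(\Z/2)^3$, since the image of $x_\lambda$ is $(12)$ or $(34)$.

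The map $\theta$ kills all conjugates of $\epsilon_0$, and sends $\lambda\epsilon_1\lambda^{-1}$ to $\overline{\delta_q}$ for $\lambda\in F$. By \eqref{values}, it kills $\cN_\chi$ but not $\epsilon_1$.

Finally, suppose $[\chi]\notin\Omega'$, so that $m=4$. Let $V_4$ be the Klein four-group. Then $I=V_4^\Delta$ is an abelian normal subgroup of $\overline L$ containing all the $\overline{\delta_q}$. Let $J'$ be the tree product formed with $\overline L/I$ in place of $\overline L$. The kernel of $J\to J'$ contains $\theta(\cN)$, meets $A\times\overline L$ in $I$, and meets the edge groups trivially. By Bass--Serre theory it has $I$ as a free factor, so it retracts onto $I$. The resulting map $\cN\to I$ kills $\cN_\chi[\cN,\cN]$ but not $\epsilon_1$.
\end{proof}

\section{Periodic arrangements in the ball}\label{periodic}

\subsection{The lattice}

Let $E=\Q(\sqrt2,\sqrt{-1})$ and $\cL=\mathcal O_E^4$, with the Hermitian form
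\[
\langle x,y\rangle=x_1\overline y_1+x_2\overline y_2+x_3\overline y_3-\sqrt2\,x_4\overline y_4.
\]
The form is definite at the second archimedean place, hence anisotropic over $E$. For $n\ge3$, the principal congruence subgroup $\Gamma(n)\subset\SU(\cL)$ acts freely and cocompactly on the space of negative lines, which we identify with the unit ball $B\subset\C^3$. A \emph{plane} is a nonempty intersection of $B$ with a complex affine hyperplane. It is \emph{rational} if it is the orthogonal complement $H_a$ of a positive vector $a\in\cL$. Rational planes are dense among all planes. By anisotropy, disjoint rational planes have disjoint closures in $\overline B$. A nonempty intersection of two distinct planes is called a \emph{line}.

The next lemma extends to higher jets Eyssidieux's theorem that the Albanese map of a deep cover is an immersion; see \cite{LP}.

\begin{lemma}\label{jets}
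Given $k$, there is $n_0\ge3$ such that the holomorphic $1$-forms on $M=\Gamma(n_0)\backslash B$ restrict to a space of dimension at least $k$ on every irreducible curve in $M$.
\end{lemma}
\begin{proof}
Let $\mathcal H\subseteq\mathcal O(B)$ be the closure of the space of functions whose differential is invariant under some $\Gamma(n)$. Some congruence subgroup has positive first Betti number (\cite{Kaz}, \cite[Chapter VIII]{BW}), so $\mathcal H$ contains a nonconstant function. It is invariant under the rational points of the special unitary group, and hence, by density, under $\SU(3,1)$.

The stabiliser of the origin acts as $\mathrm U(3)$, so $\mathcal H$ contains all homogeneous polynomials of some positive degree. It is also stable under the vector fields $\partial_j$ and $z_j\sum_iz_i\partial_i$, which lie in the complexified Lie algebra. Therefore it contains all polynomials.

Near any given point, the primitives of $\Gamma(n)$-invariant forms thus realise all $k$-jets of functions, for a suitable $n$. Since $\Gamma(n)$ is normal in the cocompact group $\Gamma(1)$, one value $n_0$ works at all points. Apply this at a smooth point of the curve.
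\end{proof}

Fix such an $n_0$. Let $v_1,v_2$ be the first two basis vectors of $\cL$. Let $\D=H_{v_1}\cap H_{v_2}$, and let $\Lambda\subset\Gamma(n_0)$ be the subgroup fixing $v_1$ and $v_2$. It acts cocompactly on the disc $\D$. By Lemma \ref{jets}, we can fix $\gamma_1,\dots,\gamma_k\in\Lambda$ that are linearly independent in $H_1(M,\Q)$.

Put $Y=\Lambda\backslash B$, and let $Y_R\subset Y$ be the closed $R$-neighbourhood of $\Lambda\backslash\D$. The group $\Lambda$ acts freely and properly on $\overline B\setminus\partial\D$. The quotient $\overline Y$ is a bundle of closed $4$-balls over $\Lambda\backslash\D$.

For a line or a point, its \emph{Hopf loop} is a small generic orbit of scalar rotation in the normal directions. Where two or three planes cross normally, it is the product of their commuting meridians. We write $B\setminus\A$ for the complement of the union of a family $\A$ of planes.

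\subsection{Twisting}\label{twisting}

Let $\E$ be a principal bundle with discrete structure group over the complement of a locally finite family of planes. Let $\mu$ be an automorphism of $\E$ with $\mu^2=1$, defined over the part of this complement lying in an open set $O\subseteq B$. Let $W\subset O$ be closed in $B$, with $B\setminus W$ simply connected, and let $\mathcal Z$ be a locally finite family of new planes contained in $W$.

The double cover of $B$ branched along $\mathcal Z$ is trivial over $B\setminus W$. Over $O$, form its fibre product with $\E$ and divide by the diagonal involution. Glue the result to $\E|_{B\setminus W}$ using a trivialisation. We call this the \emph{twist} of $\E$ by $\mu$ along $\mathcal Z$. Its monodromy around the planes of $\mathcal Z$ is $\mu$, and the monodromy around the old planes is unchanged. Local automorphisms of $\E$ commuting with $\mu$ act on the twist.

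We can perform simultaneously a family of twists whose sets $W$ form a locally finite family and whose involutions commute on overlaps. The monodromy around a new plane is then the product of the involutions used along it.

\subsection{Realising a presentation}

\begin{prop}\label{realisation}
Let $P$ be a coloured presentation over $\Lambda$. There is a $\Lambda$-invariant family $\A_0$ of rational planes, finite modulo $\Lambda$ and with closures disjoint from $\overline\D$, together with an invariant colouring by $1,2,3$, an invariant set of \emph{marked lines}, and two points $p_0,p_1\in B$, such that the following hold.
\begin{itemize}
\item[(i)] A marked line lies in exactly two planes, and they have the same colour. Exactly three planes pass through $p_j$; they cross normally and have distinct colours. These six planes lie in distinct $\Lambda$-orbits. Planes of distinct colours meet only if they pass through a common point $\lambda p_j$.
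\item[(ii)] There is a homomorphism over $\Lambda$ from $P$ to the quotient of $\pi_1(Y\setminus\A_0)$ by the squares of the meridians and the Hopf loops of the marked lines. It sends $\epsilon_j$ to a loop that lifts to the Hopf loop of $p_j$.
\item[(iii)] There are a principal $K_P$-bundle $\E_0$ over $B\setminus\A_0$, invariant open neighbourhoods $O_i\subset\overline B\setminus\partial\D$ of the closed planes of colour $i$, and automorphisms $\mu_i$ of $\E_0$ over $O_i$. The $\mu_i$ have square one and commute on overlaps. The monodromy around a plane of colour $i$ is $\mu_i$. The monodromy along the Hopf loop of $\lambda p_j$ is conjugate in $K_P$ to $\lambda\epsilon_j\lambda^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1.} \textit{Generators.} For each finite free factor choose a small cap, cut off from $\overline B$ by a real affine hyperplane. Choose the caps so that they and their $\Lambda$-translates are disjoint from one another and from $\overline\D$. A high power of a suitable loxodromic isometry moves the three closed coordinate planes into a given cap, and so does a rational isometry close to it. In this way place three planes in the cap of each factor $(\Z/2)^3$, meeting at $p_0$ and $p_1$ respectively, and one plane in each of the other caps. Let $\A_{\rm in}$ be the family of all their $\Lambda$-translates.

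The frontier of a cap is simply connected. Van Kampen's theorem, applied first in $B$ and then in $Y$, gives
\[
\pi_1(Y\setminus\A_{\rm in})=\Lambda*\Z^3*\Z^3*\Z*\dots*\Z,
\]
with meridians as the standard generators. The same computation on $\partial\overline Y$ shows that every element is represented by a loop in the boundary. The natural epimorphism onto $P$ defines a principal $K_P$-bundle $\E$ over $B\setminus\A_{\rm in}$.

\medskip
\textbf{Step 2.} \textit{Arcs.} A relation $x=gyg^{-1}$ says that the meridians of two planes $H,H'$ agree when transported along a certain path from $H$ to $H'$. We take this path in the boundary sphere. For a plane $H$ missing the origin, let $\psi_H$ be the complex affine function vanishing on $H$ with $\psi_H(0)=1$. Write $(\ ,\ )$ for the standard Hermitian product on $\C^3$.

Paths in a contact $5$-manifold can be $C^0$-approximated by disjoint embedded isotropic arcs with prescribed isotropic germs at their ends \cite{EM}. We can therefore represent each relation by a smooth unit speed arc $c\colon[0,l]\to\partial B$ from $\partial H$ to $\partial H'$ such that
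\begin{equation}\label{arc}
(c',c)=0,\qquad\Re d\psi_H(c'(0))>0,\qquad\Re d\psi_{H'}(-c'(l))>0.
\end{equation}
The inequalities can be arranged because a plane is nowhere tangent to the sphere. We may assume that the arcs are disjointly embedded in $\partial\overline Y$, and that they meet the closed planes only at their ends, each end lying on one plane. Give each arc the colour of its two planes.

Over a cap the monodromy of $\E$ is abelian. Thus the monodromy around a plane defines an automorphism of $\E$ near the closure of that plane. Extend it along the arcs by parallel transport. The defining relations of $P$ say precisely that the extensions from the two ends of an arc agree. We obtain automorphisms $\mu_i$ over thin invariant neighbourhoods $O_i$ of the closed planes and arcs of colour $i$. Distinct $O_i$ overlap only near the lines through the points $\lambda p_j$, where the $\mu_i$ commute.

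For each arc choose a thin half-tube
\[
W=\{tz\mid z\in W_\partial,\ 1-\tau_0\le t\le1\}\subset O_i,
\]
where $W_\partial$ is a closed neighbourhood of the arc in the sphere. The half-tubes and their translates are disjoint, and they meet $\A_{\rm in}$ only near the ends of the arcs. Each $B\setminus W$ is star-shaped.

\medskip
\textbf{Step 3.} \textit{Chains of small planes.} Fix an arc. For large $m$ put $\eta=l/m$, $c_j=c(j\eta)$ and $\varrho=\sqrt{1-\eta^2/2}$, and consider the planes
\[
H_j=\{z\in B\mid(z,c_j)=\varrho\},\qquad0\le j\le m.
\]
A point $z\in\overline B$ with $\Re\psi_{H_j}(z)\le0$ satisfies
\begin{equation}\label{cap}
|z-c_j|\le\sqrt{2-2\varrho}<\tfrac34\eta.
\end{equation}
In particular $H_j\subset W$ for small $\eta$.

By \eqref{arc}, $(c_{j-1},c_j)=1-\eta^2/2+O(\eta^3)$. Let $w_j$ be the point closest to the origin on the intersection of the affine hyperplanes containing $H_{j-1}$ and $H_j$. Solving the two linear equations gives
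\[
w_j=c\bigl((j-\tfrac12)\eta\bigr)+O(\eta^2),\qquad|w_j|^2=1-\eta^2/4+O(\eta^3)<1.
\]
Since $\psi_H(\varrho c_0)=1-\varrho=O(\eta^2)$ and $d\psi_H$ is nonzero on $c_0^\perp$, there is also a point $w_0\in H\cap H_0$ within $O(\eta^2)$ of $c_0$. Similarly, there is a point $w_{m+1}\in H_m\cap H'$ within $O(\eta^2)$ of $c_m$. Finally, fix points $w_{-1}\in H$ and $w_{m+2}\in H'$ close to the ends of the arc and independent of $\eta$.

By \eqref{cap} and \eqref{arc}, for small $\eta$ we have
\begin{equation}\label{visible}
\begin{aligned}
&\Re\psi_{H_j}(w_i)>0&&\text{unless }i\in\{j,j+1\},\\
&\Re\psi_H(w_i)>0&&\text{for those }w_i,\ i\ge1,\text{ in a fixed neighbourhood of }c(0),
\end{aligned}
\end{equation}
and the analogue of the second line at the other end. These are open conditions, so we may move the $H_j$ slightly to make them rational.

Let $\A_0$ consist of $\A_{\rm in}$ and the $\Lambda$-translates of all these chains. Mark the lines $H\cap H_0$, $H_{j-1}\cap H_j$ and $H_m\cap H'$, and their translates. Then (i) holds. Twisting $\E$ by $\mu_i$ along every chain of colour $i$ gives (iii).

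\medskip
\textbf{Step 4.} \textit{The relations hold.} Let $\beta$ be the polygonal path with vertices $w_{-1},\dots,w_{m+2}$. For a small fixed $\tau>0$, consider the ribbon
\[
\{t\beta(s)\mid1-\tau\le t<1\}\subset W.
\]
We have $\psi(tz)=1-t+t\psi(z)$ for each of our affine functions. Hence \eqref{visible} shows that the ribbon misses all the planes of $\A_0$.

The successive open edges of $\beta$ lie on $H,H_0,\dots,H_m,H'$ and on no other planes. At each interior vertex, $\beta$ crosses a marked line. There the two meridians have product one and square one in our quotient, so they are equal. Consequently the meridians of $H$ and $H'$ agree when transported along the other three sides of the ribbon.

As $\eta\to0$, these three sides converge to a fixed path inside $B$. Through the limiting ribbon, this path represents the given relation in $\pi_1(Y\setminus\A_{\rm in})$. That group is finitely presented. So the homotopies establishing its presentation, the description of its generators and of the $\epsilon_j$ by small loops, and the identification of the finitely many limiting paths all take place in some $Y_R$ independent of $\eta$. For small $\eta$ the chains lie outside $Y_R$. This proves (ii).
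\end{proof}

\section{Passing to a compact quotient}\label{compact}

Fix the data of Proposition \ref{realisation}. The group $\Lambda$ acts freely on $\A_0$. Choose normal vectors in $\cL$ for these planes equivariantly, and regard $\A_0$ also as a set of vectors.

\subsection{Congruence subgroups}

Consider positive vectors of $\cL$ whose norms lie in a fixed finite set. Only finitely many of them have planes meeting a given compact set. The products $\langle y,y'\rangle$ of those whose planes are within a given hyperbolic distance take finitely many values. Indeed, in both cases the quantities are integral and bounded at both archimedean places. We shall repeatedly use that elements of a fixed finite set which are congruent modulo a large integer are equal.

\begin{lemma}\label{rigid}
Let $x_1,x_2,x_3\in\cL$ be linearly independent. There is $d\ge1$ with the following property for all $n$. If $y_i\equiv x_i\pmod{dn\cL}$ and the two triples have the same Gram matrix, then $y_i=ux_i$ for some $u\in\Gamma(n)$.
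\end{lemma}
\begin{proof}
Define $x_4$ in the dual lattice $\cL^\vee$ by $\langle z,x_4\rangle=\det(x_1,x_2,x_3,z)$, and define $y_4$ similarly. The vector $x_4$ is orthogonal to the others, and $\langle x_4,x_4\rangle=\det(x_1,\dots,x_4)$ is the Gram determinant of $x_1,x_2,x_3$ divided by the discriminant of the form. This is nonzero by anisotropy. Hence the linear map $u\colon x_i\mapsto y_i$ is unitary of determinant one. All the vectors $(u-1)x_i$ lie in $dn\cL^\vee$, so $(u-1)\cL\subseteq n\cL$ if $d$ is sufficiently divisible.
\end{proof}

Fix $d$ that works for all triples $(a,v_1,v_2)$ with $a\in\A_0$, and for all independent triples $(b,a,b')$ in $\A_0$ such that $H_b$ and $H_{b'}$ meet $H_a$. There are finitely many of these modulo $\Lambda$. For a multiple $n$ of $n_0$ put
\[
\Gamma'=\Gamma(d^2n)\,\Lambda,\qquad\A=\Gamma'\A_0.
\]
Then $\Gamma'$ has finite index in $\Gamma(n_0)$, and $\A$ is locally finite.

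\begin{lemma}\label{isolation}
Let $R$ be so large that every plane of $\A_0$ comes within distance $R$ of $\D$. For large $n$ the following holds. If $g\in\Gamma'$, $a\in\A_0$ and $H_{ga}$ comes within distance $R$ of $\D$, then $ga\in\Lambda a$. If $ga=a$, then $g\in\Gamma(dn)$.
\end{lemma}
\begin{proof}
Write $g=g'\lambda'$ with $g'\in\Gamma(d^2n)$ and $\lambda'\in\Lambda$. The numbers $\langle ga,v_i\rangle$ and $\langle\lambda'a,v_i\rangle$ lie in a finite set independent of $n$. They are congruent, hence equal. Lemma \ref{rigid} gives $\lambda\in\Gamma(dn)$ fixing $v_1,v_2$ with $ga=\lambda\lambda'a$. Thus $\lambda\in\Lambda$. If $ga=a$, then $\lambda\lambda'=1$, and so $g\in\Gamma(dn)$.
\end{proof}

In particular, distinct vectors of $\A$ define distinct planes, and the colouring extends $\Gamma'$-invariantly to $\A$. From now on, \emph{marked lines} and \emph{marked points} mean all $\Gamma'$-translates of the marked lines of $\A_0$ and of $p_0,p_1$. For large $R$ they lie on exactly two and exactly three planes of $\A$, respectively.

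\subsection{Shadows}

Call two planes of $\A$ \emph{adjacent} if they form a $\Gamma'$-translate of a pair of intersecting planes of $\A_0$. Planes of $\A$ may intersect without being adjacent. Let $\pi_y\colon B\to H_y$ be the nearest point projection. For $a\in\A_0$, let $o_a$ be the point of $H_a$ nearest to $\D$, and put
\[
W_a=\{z\in B\mid\operatorname{dist}(\pi_a(z),o_a)\ge T\}.
\]
After an isometry taking $o_a$ to the origin, $\pi_a$ is a linear projection. Hence $B\setminus W_a$ is contractible, and the closure of $W_a$ shrinks to $\partial H_a$ as $T\to\infty$. Using the properness of the action of $\Lambda$, fix $T$ so large that:
\begin{itemize}
\item the family $(W_a)$ is locally finite, and $W_a\subset O_i$ when $a$ has colour $i$;
\item $W_a\cap W_b\cap W_c=\varnothing$ when $a,b,c$ have three distinct colours.
\end{itemize}
The second condition is possible because three such closed planes have no common point on the sphere.

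The following lemma is the key step.

\begin{lemma}\label{shadow}
For large $n$ the following holds. Let $y_0,\dots,y_m$, with $m\ge1$, be a path of adjacent planes such that $y_0=a\in\A_0$ and $y_1,\dots,y_m\notin\A_0$. Then $H_{y_m}\subset W_a$.
\end{lemma}
\begin{proof}
We use two constants independent of $n$. By hyperbolicity there is $\kappa_0$ such that, if the projections of $z,z'$ to a plane are at least $\kappa_0$ apart, then the geodesic $[z,z']$ comes within $\kappa_0$ of that plane. There is also $\kappa$ such that, for distinct $b,b'\in\A_0$, the set $\pi_b(H_{b'})$ lies within $\kappa$ of $H_b\cap H_{b'}$ if the planes meet, and within $\kappa$ of $o_b$ if they do not. For the first case, there are finitely many intersecting pairs modulo $\Lambda$. For the second, the closure of the union of the planes of $\A_0$ disjoint from $H_b$ misses $\partial H_b$.

\medskip
\textbf{Step 1.} \textit{Shortest sequences.} Write $(y_i,y_{i+1})=g_i(a_i,a_{i+1})$ with $g_i\in\Gamma'$ and $a_i\in\A_0$. By Lemma \ref{isolation}, we can make these choices successively so that $a_0=a$ and the labels $a_i$ match. Then $g_0$ fixes $a_0$ and $g_{i-1}^{-1}g_i$ fixes $a_i$, so all the $g_i$ lie in $\Gamma(dn)$.

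Now consider all sequences of pairs $(y_i,a_i)\in\A\times\A_0$ that begin with $(a,a)$, end at the given last plane, and satisfy
\[
y_i\notin\A_0\ \ (i\ge1),\qquad y_i\equiv a_i\!\!\pmod{dn},\qquad(y_i,y_{i+1})=u_i(a_i,a_{i+1})\ \text{ with }u_i\in\Gamma(n).
\]
Consecutive planes are no longer required to meet. We have just found one such sequence. Take a shortest one and keep the same notation. Then $a_i\ne a_{i+1}$. Put $Q_i^\pm=\pi_{y_i}(H_{y_{i\pm1}})$.

\medskip
\textbf{Step 2.} \textit{For $0<i<m$ we have $\operatorname{dist}(Q_i^-,Q_i^+)\ge2\kappa_0$.} Suppose not. We find $u\in\Gamma(n)$ with $(y_{i-1},y_{i+1})=u(a_{i-1},a_{i+1})$, so that the $i$-th term can be deleted. There are three cases.

If neither of $H_{a_{i\pm1}}$ meets $H_{a_i}$, then $u_i^{-1}u_{i-1}\in\Gamma(n)$ moves $o_{a_i}$ by at most $2\kappa_0+2\kappa$. For large $n$ it is trivial, and we take $u=u_i$.

Suppose exactly one meets it, say $H_{a_{i-1}}$. Then the plane of $u_i^{-1}y_{i-1}$ comes within $2\kappa_0+2\kappa$ of $o_{a_i}$. Given $a_i$, the vectors $u_i^{-1}y_{i-1}$ and $a_{i-1}$ thus lie in a fixed finite set. They are congruent modulo $n$, hence equal, and we take $u=u_i$.

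If both meet it, then $H_{y_{i-1}}$ and $H_{y_{i+1}}$ are within $2\kappa_0+2\kappa$ of each other. The congruent numbers $\langle y_{i-1},y_{i+1}\rangle$ and $\langle a_{i-1},a_{i+1}\rangle$ are therefore equal. So the triples $(y_{i-1},y_i,y_{i+1})$ and $(a_{i-1},a_i,a_{i+1})$ have the same Gram matrix. If they are independent, Lemma \ref{rigid} gives $u$. Otherwise, by anisotropy, they satisfy the same linear relation, and $u=u_{i-1}$ works.

\medskip
\textbf{Step 3.} \textit{We have $\operatorname{dist}(o_a,Q_0^+)\ge T+\kappa_0$.} Suppose not. If $H_{a_1}$ misses $H_a$, then $u_0$ moves $o_a$ by a bounded amount and is trivial. If it meets $H_a$, then $H_{y_1}$ comes within a bounded distance of $o_a$, and the congruent vectors $y_1,a_1$ are equal. In both cases $y_1\in\A_0$, a contradiction.

\medskip
\textbf{Step 4.} \textit{Conclusion.} We show by descending induction that $\pi_{y_i}(H_{y_m})$ lies within $\kappa_0$ of $Q_i^+$. This is clear for $i=m-1$. Assume it for some $i\ge1$. Let $z\in H_{y_m}$ and $z'=\pi_{y_{i-1}}(z)$. By Step 2, the projections of $z$ and $z'$ to $H_{y_i}$ are at least $\kappa_0$ apart. So some point $w\in[z,z']$ is within $\kappa_0$ of $H_{y_i}$. Since $\pi_{y_{i-1}}(w)=z'$ and projections do not increase distances, $z'$ is within $\kappa_0$ of $Q_{i-1}^+$. The case $i=0$ and Step 3 prove the lemma.
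\end{proof}

\subsection{Extending the bundle}

Let $M'=\Gamma'\backslash B$, let $D\subset M'$ be the image of $\A$, and put
\[
\Pi=\pi_1(M'\setminus D),\qquad K=\pi_1(B\setminus\A)=\ker(\Pi\to\Gamma').
\]
Consider the following loops, which form finitely many conjugacy classes in $\Pi$:
\begin{itemize}
\item[(R1)] the squares of the meridians and of the Hopf loops of all lines;
\item[(R2)] the Hopf loops of the marked lines;
\item[(R3)] the Hopf loops of the marked points.
\end{itemize}

\begin{prop}\label{retraction}
For large $n$ there is a homomorphism $\Phi\colon K\to K_P$ that kills all loops of types \textup{(R1)} and \textup{(R2)}. For $g\in\Gamma'$, it sends the Hopf loop of $gp_j$ to a $K_P$-conjugate of $g\epsilon_jg^{-1}$ if $g\in\Lambda$, and to $1$ otherwise.
\end{prop}
\begin{proof}
Identify the three colours with the nonzero vectors of $(\Z/2)^2$. Let $\mathcal Z$ be a connected component of the adjacency graph on $\A\setminus\A_0$. Let $I$ be the set of colours of the planes of $\A_0$ adjacent to $\mathcal Z$, and for each $i\in I$ choose one such plane $a_i$. By Lemma \ref{shadow}, all planes of $\mathcal Z$ lie in $\bigcap_{i\in I}W_{a_i}$. Hence $|I|\le2$.

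The colours in $I$ are therefore linearly independent. Choose linear forms $\sigma_i\colon(\Z/2)^2\to\Z/2$, for $i\in I$, dual to them. Assign a plane $y\in\mathcal Z$ to $a_i$ whenever $\sigma_i$ is nonzero on the colour of $y$. Do this for every component. Then twist $\E_0$, for each $a\in\A_0$ of colour $i$, by $\mu_i$ along the planes assigned to $a$. These planes lie in $W_a\subset O_i$, so subsection \ref{twisting} applies. Let $\Phi$ be the monodromy of the resulting bundle, restricted to $B\setminus\A$.

The monodromy around a plane $y\in\mathcal Z$ of colour $c$ is
\begin{equation}\label{monodromy}
\prod_{i\in I}\mu_i^{\sigma_i(c)}.
\end{equation}
The same formula gives the monodromy around every plane of $\A_0$ adjacent to $\mathcal Z$. Near any point of $B$, the local monodromy lies in a group generated by commuting involutions $\mu_i$. This kills (R1), including at the intersections of non-adjacent planes.

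The two planes through a marked line are adjacent and have the same colour. Their monodromies agree, by \eqref{monodromy} or, if both belong to $\A_0$, by Proposition \ref{realisation}(iii). This kills (R2).

The three planes through $gp_j$ are pairwise adjacent and their colours sum to zero. If one of them is outside $\A_0$, formula \eqref{monodromy} applies to all three with the same $\mathcal Z$, and the product of the monodromies is trivial. If all three belong to $\A_0$, then $gp_j=\lambda p_j$ for some $\lambda\in\Lambda$, by Proposition \ref{realisation}(i) and Lemma \ref{isolation}. Since $\Gamma'$ acts freely, $g=\lambda$. The monodromy of this loop is then the same as in $\E_0$.
\end{proof}

\section{The second BNSR sets of a projective group}\label{proof of A}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{effective}. Assume (i). Take $M$, $\Lambda$ and $\gamma_1,\dots,\gamma_k$ from Section \ref{periodic}, then $P$ from Proposition \ref{presentation}, and then $\A_0$ from Proposition \ref{realisation}.

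Since $P$ is finitely presented, Proposition \ref{realisation}(ii) remains true with $Y_R$ in place of $Y$ for large $R$. Fix such an $R$, and take $n$ large enough for the results of Section \ref{compact}. Let $N^\flat\subset\Pi$ be the normal closure of (R1) and (R2), and let $N$ be the normal closure of (R1)--(R3). By Lemma \ref{isolation}, $Y_R\setminus\A_0$ maps into $M'\setminus D$. We obtain a homomorphism
\[
\iota\colon P\to\Pi/N^\flat
\]
over $\Lambda\to\Gamma'$ which sends $\epsilon_j$ to the Hopf loop of $p_j$. Choose finitely many normal generators of $N$ of the types (R1)--(R3), those of the last type being these two loops. Put $G_1=\Pi/N$.

\medskip
\textbf{Step 1.} \textit{The group $G_1$ is projective.} Blow up the two marked points of the projective threefold $M'$. The complement of the strict transform $\widehat D$ of $D$ has as its fundamental group the quotient of $\Pi$ by (R3). By \cite[Part II, 1.2]{GM}, so does $S\setminus\widehat D$ for a general very ample surface $S$.

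The surface $S$ meets every component of $\widehat D$ and the image of every line. The singularities of $S\cap\widehat D$ are ordinary multiple points, located on the lines. Blow them all up. The total transform has simple normal crossings, and the meridians of the exceptional curves are the Hopf loops of the lines. Omit from this divisor the exceptional curves over the marked lines, and apply Lemma \ref{orbifold}. We get a smooth projective surface with fundamental group $G_1$.

\medskip
\textbf{Step 2.} \textit{The characters.} Identify $H^1(M,\R)$ with the space of holomorphic $1$-forms by taking real parts. Call a form \emph{bad} if its pullback to $B$, or to a plane or line of $\A$, has a non-isolated zero. Modulo $\Gamma'$ these submanifolds give finitely many compact manifolds immersed in $M$. Hence the bad forms constitute a closed cone.

A bad form pulls back to zero on some curve in $M$, and so vanishes on the abelian subvariety of $\operatorname{Alb}(M)$ generated by that curve. There are countably many abelian subvarieties. By Lemma \ref{jets}, the bad cone therefore lies in a countable union of subspaces of real codimension at least $2k$.

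It follows that the real $k$-dimensional subspaces containing no nonzero bad form make up a dense open subset of the Grassmannian. Choose a rational one that pairs nondegenerately with $\gamma_1,\dots,\gamma_k$. It defines a homomorphism $\phi\colon\Gamma(n_0)\to\Q^k$ with $\phi(\gamma_j)=e_j$. Through $\phi$, every nonzero character $\chi$ of $\Z^k$ gives compatible characters of $P$, $\Pi$ and $G_1$. By Theorem \ref{lefschetz theorem},
\[
[\chi]\in\Sigma^2(\Pi).
\]

\medskip
\textbf{Step 3.} \textit{We have $N^\flat\subseteq N_\chi$.} The form representing $\chi$ is nonzero on each plane and line of $\A$. So $\chi$ is nonzero on the stabiliser of that plane or line. Represent an element of the stabiliser with $\chi>0$ by a loop avoiding the smaller strata, and push this loop off $D$. Rotating it in the normal directions gives a torus. Thus the resulting element of $\Pi$ commutes with the meridian or the Hopf loop in question. Multiplying a conjugating element by a high power of it, we see that every conjugate of a loop (R1) or (R2) lies in $N_\chi$.

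\medskip
\textbf{Step 4.} \textit{Comparison with $P$.} If $\epsilon_0,\epsilon_1\in\cN_\chi$, then applying $\iota$ and Step 3 shows that the two relators (R3) lie in $N_\chi$. Conversely, Proposition \ref{retraction} gives
\[
\Phi(N)\subseteq\cN,\qquad\Phi(N_\chi)\subseteq\cN_\chi,
\]
and $\Phi$ sends these two relators to $K_P$-conjugates of $\epsilon_0$ and $\epsilon_1$. So if they lie in $N_\chi$, then $\epsilon_0,\epsilon_1\in\cN_\chi$. Both arguments apply equally to $N_\chi[N,N]$ and $\cN_\chi[\cN,\cN]$. By Lemma \ref{criterion} and Proposition \ref{presentation},
\[
[\chi]\in\Sigma^2(G_1)\iff[\chi]\in\Omega,\qquad[\chi]\in\Sigma^2(G_1;\Z)\iff[\chi]\in\Omega',
\]
and $[\chi]\in\Sigma^1(G_1)$ for every $\chi$.

Finally, let $G\subseteq G_1$ be the preimage of $\Z^k$ under $\phi$. It has finite index, so it is the fundamental group of a smooth projective surface and has the same slices. It surjects onto $\Z^k$ because $\phi(\gamma_j)=e_j$. The kernel is finitely generated by Theorem \ref{kernels}.
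\end{proof}

\section{Applications}\label{applications}

\begin{proof}[Proof of Theorem \ref{main bb}]
Apply Theorem \ref{main} with $k=1$, $\Omega=\varnothing$ and $\Omega'=\Sph^0$, and use Theorem \ref{kernels}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main shapes}]
Take $\Omega=\Omega'$. For (i), let it be one point of $\Sph^0$. For (ii), let it be the complement of $[(1,\sqrt2)]$ in $\Sph^1$. For (iii), let it be the complement of the set of points $[(1,t)]$ with $t$ in the middle-thirds Cantor set. All these sets are effectively open. The last assertion holds because tropical varieties are finite unions of polyhedra with rational slopes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main undecidable}]
Let $I\subset\mathbb N$ be recursively enumerable but not recursive. Put
\[
\Omega=\Omega'=\{\pm[(1,t)]\mid|t-m|<\tfrac12\text{ for some }m\in I\}\subset\Sph^1,
\]
and let $\phi=(\phi_1,\phi_2)$ be given by Theorem \ref{main}(iii). By Theorem \ref{kernels}, the kernel of $\phi_1+m\phi_2$ is finitely presented if and only if $m\in I$.
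\end{proof}

\appendix
\section{A Lefschetz theorem for complements of geodesic divisors}\label{lefschetz}

Let $\Gamma'$ be a cocompact lattice acting freely on $B$, and let $\A$ be a locally finite invariant family of planes with image $D\subset M'=\Gamma'\backslash B$. A \emph{flat} is $B$ itself or a nonempty intersection of planes of $\A$.

\begin{thrm}\label{lefschetz theorem}
Let $\omega$ be a holomorphic $1$-form on $M'$ whose pullback to every flat of positive dimension has only isolated zeros. Then $[\Re\omega]\in\Sigma^2(\pi_1(M'\setminus D))$.
\end{thrm}

For empty $D$ this is contained in \cite{LP}, following \cite{Sim}.

\begin{proof}
Call a point \emph{critical} for a closed real $1$-form if the form vanishes there on the smallest flat through the point. Zero-dimensional flats are always critical. The form $\Re\omega$ has finitely many critical points on $M'$. We change it within its cohomology class, and write $h\colon B\to\R$ for a primitive.

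\medskip
\textbf{Step 1.} \textit{A normal form.} Near each critical point add to $h$ the real part of a small generic complex linear function, multiplied by a cut-off. By Sard's theorem, the new critical points on each flat of positive dimension are nondegenerate and lie on no smaller flat. At a critical point $x$ whose smallest flat has codimension $c$, we then have coordinates $(w,z)\in\C^{3-c}\times\C^c$ in which the planes are defined by a central arrangement $\mathcal B$ in $\C^c$ and
\[
h=h(x)+\Re\Bigl(\sum w_j^2+l(z)\Bigr)+O\bigl(|z|(|z|+|w|)\bigr).
\]
Here the linear form $l$ is nonzero on every flat of $\mathcal B$ of positive dimension.

Apply the dilations $(w,z)\mapsto(tw,t^2z)$ and divide by $t^2$. As $t\to0$, the remainder tends to zero in $C^1$ on compact sets. We can therefore cut it off at a small scale without creating critical points. From now on the remainder is zero near $x$.

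\medskip
\textbf{Step 2.} \textit{The local pair.} We claim that for a small ball $O'$ centred at $x$ in these coordinates, the pair
\begin{equation}\label{local pair}
\bigl(O'\setminus\A,\ (O'\setminus\A)\cap\{h>h(x)\}\bigr)
\end{equation}
is $2$-connected. Using the dilations, replace $O'$ by $\C^3$. Write $w=u+\sqrt{-1}\,v$ and shrink $v$ to zero. By dilating $u$, we may then replace the subset $\{|u|^2+\Re l>0\}$ by $\{u\ne0\}\cup\{\Re l>0\}$. So the pair is weakly equivalent to the product of pairs
\[
(\R^{3-c},\R^{3-c}\setminus0)\times(\C^c\setminus\mathcal B,\ \{\Re l>0\}\setminus\mathcal B).
\]
The first factor is $(2-c)$-connected. In the second, the subspace retracts by scalar multiplication onto the generic affine section $\{l=1\}\setminus\mathcal B$. This factor is $(c-1)$-connected by the Lefschetz theorem \cite[Part II, 1.2]{GM}; for $c=0$ the assertion is vacuous. The product is thus $2$-connected.

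\medskip
\textbf{Step 3.} \textit{A flow.} A constant vector field along the smallest flat through a point is tangent to all nearby planes. By a partition of unity, there is a smooth $\Gamma'$-invariant vector field $\xi$ tangent to all the planes, vanishing at the critical points, and with $dh(\xi)>0$ elsewhere. Its flow is complete and preserves $B\setminus\A$. Since $M'$ is compact, a forward trajectory on which $h$ is bounded converges to a critical point.

Choose invariant families of small balls $O''_x\Subset O'_x\Subset O_x$ around the critical points, with the closures of the $O_x$ disjoint. There is $\eta>0$ such that $h$ increases by at least $\eta$ along any trajectory going from $O''_x$ out of $O'_x$, or from $O'_x$ out of $O_x$.

\medskip
\textbf{Step 4.} \textit{Raising a complex.} Let $Q$ be a finite complex of dimension at most two, mapped into $\{h>s\}\setminus\A$. Suppose that a subcomplex $Q_0$ is mapped into $\{h>t\}$, where $t\ge s+\eta$. We deform the map within $B\setminus\A$ into $\{h>s+\eta\}$, keeping $Q_0$ in $\{h>t\}$.

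The points of $Q$ whose trajectories never rise above $s+\eta$ form a compact set. Each of these trajectories converges to a critical point $x$ with $s<h(x)\le s+\eta$. By compactness, after flowing for a long time every point still at height at most $s+\eta$ has visited $O''_x$ for one of finitely many such $x$. It has gained less than $\eta$, so it lies in $O'_x$.

Subdivide $Q$ so that each simplex meeting $\{h\le s+\eta\}$ is mapped into one of these $O'_x$, and let $Q_x$ be the union of those simplices. The frontier of $Q_x$ and $Q_x\cap Q_0$ lie above $h(x)$. By the $2$-connectedness of \eqref{local pair}, we can deform $Q_x$, relative to these subsets, into $O'_x\cap\{h>h(x)\}$. Trajectories starting there cannot converge to $x$, so they leave $O_x$ and rise above $s+\eta$. Flowing once more gives the required deformation.

\medskip
\textbf{Step 5.} \textit{Conclusion.} Iterating Step 4 shows that $(B\setminus\A,\{h>t\}\setminus\A)$ is $2$-connected for every $t$. Hence the sets $\{h>t\}$ in the universal cover of $M'\setminus D$ are connected and simply connected.

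Triangulate $(M',D)$ and subdivide barycentrically. Then $M'\setminus D$ deformation retracts onto a finite complex, along segments inside simplices. The lifted deformation changes $h$ by a bounded amount. The superlevel sets in the universal cover of this finite complex therefore become connected and simply connected after a bounded lowering of the level. This is the definition of $\Sigma^2$.
\end{proof}

\end{document}
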